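\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem*{Theorem*}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\sk}{\operatorname{sk}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\map}{\operatorname{map}}
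\newcommand{\id}{\operatorname{id}}

\title[The Whitehead conjecture for $ku$ and for $p$-groups]{The Whitehead conjecture for connective $K$-theory and for finite $p$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the conjecture of Arone and Lesh that their filtrations of connective complex $K$-theory give exact complexes of $p$-local spectra. The proof works equivariantly for every finite $p$-group, and it also establishes the equivariant Whitehead conjecture for the symmetric products of the sphere spectrum.
\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}
Global homotopy theory treats the equivariant forms of a cohomology theory, for all groups together, as one object. For finite groups these objects are modeled by symmetric spectra \cite{Hau19}. Several filtrations of classical homotopy theory exist globally, and one would like to know how their equivariant homotopy groups change from one stage to the next. We consider three of them: the symmetric products
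\[ \mathbb{S}=Sp^1\to Sp^2\to \dots \to H\Z, \]
the modified rank filtration
\[ ku^1\to ku^2\to\dots\to ku \]
of connective complex $K$-theory, and the complexity filtration
\[ ku=A_0\to A_1\to\dots\to H\Z, \]
in which $A_n$ is the homotopy pushout of $Sp^n\leftarrow ku^n\to ku$. The last two are due to Arone and Lesh \cite{AL07,AL10}, and their global forms to Hausmann and Ostermayr \cite{HO20}. The rank filtration is the topological counterpart of the filtration of global algebraic $K$-theory in \cite[Sec.~6.3]{Hau19}.

Non-equivariantly, the symmetric products are governed by the Whitehead conjecture, proved by Kuhn \cite{Kuh82} for $p=2$ and by Kuhn and Priddy \cite{KP85} for odd $p$. It says that $Sp^{p^k}\to Sp^{p^{k+1}}$ is zero on $p$-local homotopy groups of positive degree. The case $k=0$ is the Kahn--Priddy theorem. Arone and Lesh conjectured that their two filtrations behave in the same way; this is the \emph{$bu$-analogue of the Whitehead conjecture} of \cite{AL07,AL10}. Its first step is Segal's splitting of $Q(\C P^\infty)\to BU$ \cite{Seg73}.

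Equivariantly, Schwede computed $\pi_0^G(Sp^n)$ \cite{Sch17} and Hausmann computed the rational groups $\pi_*^G(Sp^n)\otimes\mathbb{Q}$ \cite{Hau18}. Sankar studied the $p$-local subquotients of the symmetric products for $p$-groups \cite{San19}. The subquotients and the groups $\pi_0^G$ of the other two filtrations are described in \cite{HO20}, and a global form of Segal's splitting is proved in \cite{Sch26}.

Our main result proves the conjecture of Arone and Lesh, and it shows that all three exactness statements hold over the global family of finite $p$-groups.

\begin{Theorem*}[Theorem \ref{thm:main} and Corollary \ref{cor:main}]
Let $p$ be a prime and $G$ a finite $p$-group. Let $R^\bullet$ be one of the filtered $G$-spectra $Sp^\bullet$, $ku^\bullet$ or $\Sigma^{-1}A_\bullet/A_0$, localized at $p$, and let $R$ be its colimit. Then $R^{n-1}\to R^n$ is an equivalence unless $n$ is a power of $p$, and the complex
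\[ \dots\to L_2\to L_1\to L_0\to R,\qquad L_k=\Sigma^{-k}\bigl(R^{p^k}/R^{p^k-1}\bigr), \]
is exact in the following sense. It is spliced from fiber sequences $E_{k+1}\to L_k\to E_k$ with $E_0=R$, and each map $\Omega^\infty\Sigma L_k\to\Omega^\infty\Sigma E_k$ has an equivariant section up to homotopy.

In particular, a class in $\pi_*^G(R^n)$ that vanishes in $\pi_*^G(R)$ already vanishes in $\pi_*^G(R^{pn})$.
\end{Theorem*}

For the trivial group, the case of $Sp^\bullet$ is the theorem of Kuhn and Priddy, which we do not use, and the other two cases are the conjecture of Arone and Lesh. The hypothesis that $G$ is a $p$-group cannot be dropped (Section \ref{sec:nonp}). Arone and Lesh also proposed that a particular contraction is supplied by the Weiss tower of $V\mapsto BU(V)$. We do not compare our sections with that one.

The proof starts from the bar resolution of the infinite unitary group $U\simeq\Omega^\infty\Sigma ku$, which is exact for formal reasons. We filter this resolution by rank. By Miller's theorem \cite{Mil85,Cra87} the filtration splits in each simplicial degree. It therefore suffices to show that the part of rank $n$ is contractible away from the degree $\log_p n$. That part is the image of a complex of transfer maps in the Burnside category of $U(n)$, indexed by chains of orthogonal decompositions of $\C^n$. The central step is Theorem \ref{thm:pure}, where we contract this complex by testing it against simple Mackey functors. The resolution for the symmetric products turns out to be a retract of the one for $ku$ on associated graded complexes, and this gives the other two cases.

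The idea of deducing the Whitehead conjecture from a vanishing theorem for Bredon homology is due to Arone, Dwyer and Lesh, who proved such a theorem for partition complexes \cite{ADL16}. Two ingredients of the unitary case are also known. Bergner, Joachimi, Lesh, Stojanoska and Wickelgren classified the $p$-toral subgroups whose fixed decompositions form a non-contractible space \cite{BJLSW19}, and Arone and Lesh identified a symplectic building among these spaces \cite{AL20}. We prove both in the form we need. The use of simple Mackey functors and of split complexes follows Th\'evenaz and Webb \cite{TW90,Web91}. What we add is the rank-filtered resolution of $U$, and the observation that simple functors do not see any of the other non-contractible fixed point spaces.

\textbf{Organization}: Section \ref{sec:filt} recalls the filtrations and introduces the simplicial space of decompositions. Section \ref{sec:burnside} contracts the associated complex in the Burnside category. In Section \ref{sec:bar} we construct the filtered bar resolutions and identify their subquotients. Section \ref{sec:exact} deduces the main theorem, and Section \ref{sec:exa} discusses examples.

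\section{Filtrations}\label{sec:filt}
Throughout, $p$ is a prime, $G$ is a finite $p$-group and $\U$ is a complete complex $G$-universe. Equivariant spectra are genuine. Colimits of spectra and realizations of simplicial objects are homotopy colimits. A $G$-space is \emph{$G$-connected} if all of its fixed point spaces are connected.

\subsection{Definition}
A \emph{filtered $G$-space} is a based $G$-space $Y$ which is the union of a sequence of closed $G$-cofibrations $*=F_0Y\subset F_1Y\subset\dots$. We write $\gr_nY=F_nY/F_{n-1}Y$, and we say that points of $F_nY$ have weight at most $n$.

\begin{Def}[Configuration spaces]
For a based $G$-space $Z$, let $K_u(Z)$ be the space of finite configurations of points of $Z$, labeled by pairwise orthogonal finite-dimensional subspaces of $\U$. Labels are added when points collide, and a point disappears if it is the basepoint or has label zero. We filter $K_u(Z)$ by the total dimension of the labels. Let $K_s(Z)$ be the infinite symmetric product of $Z$, filtered by the finite symmetric products. The orthogonal $G$-spectra $ku^n$ and $Sp^n$ are given by
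\[ ku^n(V)=F_nK_u(S^V),\qquad Sp^n(V)=F_nK_s(S^V). \]
\end{Def}

Replacing each label by its dimension gives a filtered map $K_u(Z)\to K_s(Z)$, and hence the maps $ku^n\to Sp^n$ that define $A_n$. The global spectra of \cite{HO20} use labels in a universe that depends on $V$. This does not affect the underlying filtered $G$-spectrum, since embeddings of complete universes induce filtered $G$-homotopy equivalences.

\subsection{Homotopy orbits}
Let $H=U(n)$, and let $\mathbf{L}$ be the $(G\times H)$-space of linear isometric embeddings $\C^n\to\U$. Its fixed points are contractible for graphs of homomorphisms from subgroups of $G$ to $H$, and empty for all other subgroups. The functor $Y\mapsto \mathbf{L}_+\wedge_HY$ on based $H$-spaces extends to an exact functor
\[ \Psi\colon\{H\text{-spectra}\}\to\{G\text{-spectra}\}, \]
because $\mathbf{L}_+\wedge Y$ is $H$-free \cite[Sec.~II.2]{LMS86}.

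\begin{Lemma}\label{lem:psi}
Let $f$ be a map of $p$-local $H$-spectra such that the geometric fixed point map $\Phi^Jf$ is an equivalence for every finite $p$-subgroup $J$ of $H$. Then $\Psi f$ is an equivalence.
\end{Lemma}
\begin{proof}
Since $G$ is a $p$-group, every isotropy group of $\mathbf{L}$ projects to a finite $p$-subgroup of $H$. Hence $\mathbf{L}_+\wedge f$ is an equivalence on all geometric fixed points.
\end{proof}

The spectral theorem identifies $K_u(S^1)$ with the infinite unitary group $U$ of $\U$. The subspace $F_nU$ consists of those $g$ for which $g-1$ has rank at most $n$. By the Cayley transform, $\gr_nU$ is the Thom space of the bundle with fiber $\Lie U(A)$ over the space of $n$-planes $A\subset\U$. In other words, $\gr_nU=\Psi(S^{\Lie H})$. The following is Miller's splitting, with the proof of \cite{Cra87}.

\begin{Lemma}\label{lem:miller}
The map $\Sigma^\infty F_nU\to\Sigma^\infty\gr_nU$ of $G$-spectra has a section.
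\end{Lemma}
\begin{proof}
Let $H$ act on itself by conjugation. Extending unitary maps by the identity gives a map $\Psi(H_+)\to F_nU$. Its composite with the projection to $\gr_nU$ is $\Psi(c)$, where $c\colon H_+\to S^{\Lie H}$ is the collapse map of the Cayley chart. So it suffices to find a stable $H$-equivariant section of $c$.

Let $\mathfrak{p}$ be the space of hermitian matrices. Polar decomposition gives an equivariant open embedding $H\times\mathfrak{p}\to M_n(\C)$, with collapse map $S^{M_n(\C)}\to H_+\wedge S^{\mathfrak{p}}$. Its composite with $c$ is the collapse map of an equivariant open embedding $\Lie H\times\mathfrak{p}\to M_n(\C)$. Translation and scaling deform this embedding to its derivative at the origin, so the composite is an equivalence.
\end{proof}

\subsection{Decompositions}
For a compact Lie group $H$, let $\OO_H$ be the category of $H$-spaces that are finite disjoint unions of orbits. For $Z\in\OO_H$ we let $\theta(Z)$ be the one-point compactification of
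\[ \{(z,x)\mid z\in Z,\ x\in\Lie H_z\}, \]
where $H_z$ is the stabilizer. An equivariant map can only enlarge stabilizers, so $\theta$ is a functor from $\OO_H$ to based $H$-spaces.

Now let $H=U(n)$. Let $\D$ be the poset of unordered decompositions of $\C^n$ into non-zero pairwise orthogonal subspaces, which we call \emph{parts}. We write $\lambda\le\mu$ if $\lambda$ refines $\mu$. The largest element $\hat1$ has a single part, and we put $\D'=\D\setminus\{\hat1\}$. The chains $\lambda_0\le\dots\le\lambda_j$ form simplicial objects $\D'_\bullet\subset\D_\bullet$ in $\OO_H$. The stabilizer of such a chain has Lie algebra $\bigoplus_{A\in\lambda_0}\Lie U(A)$.

\begin{Def}
We let $X(n)_\bullet$ be the simplicial based $U(n)$-space $\theta(\D_\bullet)/\theta(\D'_\bullet)$.
\end{Def}

The non-degenerate part of $X(n)_j$ is indexed by the chains $\lambda_0<\dots<\lambda_j=\hat1$. It is trivial for $j\geq n$.

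\section{The complex of decompositions}\label{sec:burnside}
\begin{Def}[Pure complexes]
A chain complex in an additive category is \emph{contractible in a set of degrees} if there is an endomorphism $s$ of degree one such that $ds+sd=\id$ in those degrees. It is \emph{pure of weight $n$} if it is bounded and contractible in the set of all degrees $j$ with $p^j\neq n$.
\end{Def}

A retract of a pure complex is pure. The goal of this section is the following.

\begin{Theorem}\label{thm:pure}
The normalized chain complex of $\Psi(\Sigma^\infty X(n)_\bullet)_{(p)}$, taken in the homotopy category of $G$-spectra, is pure of weight $n$.
\end{Theorem}

\subsection{The Burnside category}
For a compact Lie group $H$ and $Z\in\OO_H$ we put
\[ t_H(Z)=D(\Sigma^\infty\theta(Z))\wedge S^{\Lie H}, \]
where $D$ denotes the Spanier--Whitehead dual. This is a contravariant functor of $Z$. The Wirthm\"uller isomorphism \cite[Sec.~II.6]{LMS86} gives $t_H(H/J)\simeq\Sigma^\infty H/J_+$. For finite $J$, it identifies $t_H(H\to H/J)$ with the transfer of this finite covering.

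\begin{Lemma}\label{lem:phi}
Let $Q$ be a closed subgroup of $H$, with Weyl group $W=N_H(Q)/Q$. There is an equivalence of $W$-spectra $\Phi^Qt_H(Z)\simeq t_W(Z^Q)$, natural in $Z\in\OO_H$.
\end{Lemma}
\begin{proof}
The space $Z^Q$ is a finite union of $W$-orbits \cite[Cor.~II.5.7]{Bre72}. Put $\mathfrak{z}=(\Lie Q)^Q$. For $z\in Z^Q$ we have $\Lie W_z=(\Lie H_z/\Lie Q)^Q$. An invariant inner product therefore gives compatible splittings
\[ (\Lie H_z)^Q=\mathfrak{z}\oplus\Lie W_z,\qquad(\Lie H)^Q=\mathfrak{z}\oplus\Lie W. \]
The functor $\Phi^Q$ is symmetric monoidal, so it preserves duals, and the two copies of $S^{\mathfrak{z}}$ cancel.
\end{proof}

From now on $H=U(n)$. Let $\B$ be the full subcategory of the homotopy category of $H$-spectra on the finite sums of orbits $\Sigma^\infty H/J_+$. We abbreviate this object to $H/J$. Let $\mathcal{C}$ be the normalized cochain complex of the pair $(\D_\bullet,\D'_\bullet)$ with coefficients in $t_H$. It is a bounded complex in $\B$. The contravariant additive functor
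\[ \Lambda(Y)=\Psi(DY\wedge S^{\Lie H})_{(p)} \]
takes $\mathcal{C}$ to the complex of Theorem \ref{thm:pure}.

Let $\chi\in\pi_0^H(\mathbb{S})$ be the Euler characteristic of the $H$-manifold $H/(U(1)\wr\Sigma_n)$. The degree $\chi_Q$ of $\Phi^Q\chi$ is the Euler characteristic of the $Q$-fixed points of this manifold. We have $\chi_{\{e\}}=1$. It follows that $\chi_Q\equiv1$ modulo $p$ whenever $Q$ is \emph{$p$-toral}, which means that its identity component is a torus and $\pi_0Q$ is a $p$-group. By Lemma \ref{lem:psi}, the functor $\Lambda$ inverts multiplication by $\chi$.

\begin{Def}
The category $\A$ is obtained from $\B$ by localizing the morphism groups at $p$, inverting $\chi$, and dividing out the morphisms that $\Lambda$ sends to zero.
\end{Def}

\subsection{Simple functors}
An additive functor from $\A$ to abelian groups, of either variance, is \emph{simple} if it is non-zero and has no other non-zero subfunctor. If a finite group $B$ acts on a module $V$, we write $N_B=\sum_{b\in B}b$ for the norm.

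\begin{Prop}\label{prop:simple}
Let $S$ be a simple functor on $\A$. Let $Q$ be minimal among the closed subgroups with $S(H/Q)\neq0$, let $W$ be its Weyl group, and put $V=S(H/Q)$.
\begin{enumerate}[(i)]
\item The group $Q$ is $p$-toral, $V$ is a simple $\F_p[\pi_0W]$-module, and all values of $S$ are finite.
\item If $S$ is covariant, there is a contravariant functor $\V$ on $\OO_W$, taking disjoint unions to direct sums, and a natural isomorphism $S(t_H(Z))\cong\V(Z^Q)$. Moreover $\V(W/B)=0$ if $B$ is infinite, and $\V(W/B)\cong N_BV$ if $B$ is finite.
\end{enumerate}
\end{Prop}
\begin{proof}
A minimal $Q$ exists by the descending chain condition for closed subgroups. For a connective $H$-spectrum $Y$, the map
\[ [H/Q,Y]^H=\pi_0^Q(Y)\to\pi_0(\Phi^QY) \]
is surjective, and its kernel is generated by transfers from proper subgroups of $Q$ \cite[Prop.~3.3.11]{Sch18}. These transfers factor through orbits on which $S$ vanishes. So for $Y\in\B$ the effect of a morphism $H/Q\to Y$ on $S$ depends only on its class in $\pi_0(\Phi^QY)$. In particular, the endomorphisms of $H/Q$ in $\B$ act on $V$ through $\Z[\pi_0W]$, and $\chi$ acts by the integer $\chi_Q$.

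(i) Since $\chi$ is invertible, $\chi_Q$ is non-zero. Thus $Q$ is subconjugate to $U(1)\wr\Sigma_n$, and its identity component is a torus.

The $p$-local Burnside ring of $\pi_0Q$ contains an idempotent $b$ with mark $0$ at the $p$-subgroups and mark $1$ at all other subgroups \cite{Dre69}. Inflation and induction turn $b$ into an idempotent endomorphism of the $p$-localization of $H/Q$. Its image restricts to zero on every finite $p$-subgroup of $H$, and hence so does the dual of its image. So $\Lambda(b)=0$ by Lemma \ref{lem:psi}, and $b=0$ in $\A$. If $\pi_0Q$ were not a $p$-group, then $b$ would act on $V$ as the identity. Therefore $Q$ is $p$-toral.

It follows that $\chi_Q$ is a unit in $\Z_{(p)}$. Since $S$ is simple, $V$ is a simple module over the endomorphisms of $H/Q$ in $\A$, that is, over $\Z_{(p)}[\pi_0W]$. Such a module is finite and is killed by $p$.

Suppose that $S$ is covariant. It is generated by $V$, so $S(Y)$ is a quotient of $\pi_0(\Phi^QY)\otimes_{\pi_0W}V$. Suppose instead that $S$ is contravariant. An element of $S(Y)$ that is killed by all morphisms $H/Q\to Y$ generates a proper subfunctor, and so is zero. Hence $S(Y)$ embeds into $\Hom(\pi_0(\Phi^QY),V)$. In both cases $S(Y)$ is finite.

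(ii) An element of $S(Y)$ that is killed by all morphisms $Y\to H/Q$ is zero, for the same reason. So $S(Y)$ is the quotient of $\pi_0(\Phi^QY)\otimes_{\pi_0W}V$ by the common kernel of the maps to $V$ that are induced by morphisms $Y\to H/Q$.

For a $W$-spectrum $Y'$, define $S'(Y')$ to be the quotient of $\pi_0(Y')\otimes_{\pi_0W}V$ by the common kernel of the maps to $V$ that are induced by morphisms $Y'\to\Sigma^\infty W_+$. This is an additive functor. Since $W$ is a free $B$-space, the Adams isomorphism gives
\[ [\Sigma^\infty W/B_+,\Sigma^\infty W_+]^W=\pi_0^B(\Sigma^\infty W_+)\cong\pi_0\bigl(\Sigma^\infty W_+\wedge_BS^{\Lie B}\bigr). \]
This group is zero if $B$ is infinite. If $B$ is finite, it is generated by the $W$-translates of the transfer. The transfer induces the norm map from the coinvariants $V_B$ to $V$. So $S'(\Sigma^\infty W/B_+)$ is zero in the first case and is $N_BV$ in the second.

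Finally, let $Z\in\OO_H$. A point $z\in Z^Q$ defines a map $H/Q\to Z$. By Lemma \ref{lem:phi}, applying $\Phi^Qt_H$ to it gives $t_W$ of the orbit map $W\to Z^Q$ through $z$. If $W_z$ is finite, this is the transfer on the orbit of $z$ and is zero on the other orbits. Hence every morphism $\Phi^Qt_H(Z)\to\Sigma^\infty W_+$ comes from a morphism $t_H(Z)\to H/Q$. Thus $S(t_H(Z))\cong S'(t_W(Z^Q))$ naturally, and we can take $\V=S'\circ t_W$.
\end{proof}

\subsection{Fixed decompositions}
\begin{Prop}\label{prop:vanish}
Let $S$ be a covariant simple functor on $\A$. Then $H^j(S(\mathcal{C}))=0$ unless $n=p^j$.
\end{Prop}
\begin{proof}
Let $Q$, $W$, $V$ and $\V$ be as in Proposition \ref{prop:simple}. Then $S(\mathcal{C})$ is the normalized cochain complex of the pair $(\D^Q_\bullet,(\D'_\bullet)^Q)$ with coefficients in $\V$. In degree $j$ it is the sum of the groups $\V(W/W_\sigma)$, over the $W$-orbits of $Q$-invariant chains
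\[ \sigma=(\lambda_0<\dots<\lambda_j=\hat1). \]
The scalars $S^1\subset H$ act trivially on $\D$. If they are not contained in $Q$, then every $W_\sigma$ is infinite and $S(\mathcal{C})=0$. So we assume $S^1\subset Q$, put $\bar Q=Q/S^1$, and distinguish three cases.

\emph{Case 1: $\bar Q$ is not an elementary abelian $p$-group.} We follow \cite{BJLSW19}, but work with a characteristic subgroup in order to obtain a $W$-equivariant contraction. Let $\bar Q_1$ be the intersection of the kernels of all continuous homomorphisms $\bar Q\to\Z/p$. It is non-trivial and contains the identity component. Let $\bar J$ consist of the elements $x\in\bar Q_1$ that are central in $\bar Q$ and satisfy $x^p=1$. This group is non-trivial. Indeed, for finite $\bar Q$ every non-trivial normal subgroup meets the center. For infinite $\bar Q$, the $p$-group $\pi_0\bar Q$ fixes an element of order $p$ in the identity component.

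Let $J\subset Q$ be the preimage of $\bar J$. It is normalized by $N_H(Q)$. The commutator with a fixed element of $J$ is a homomorphism from $\bar Q$ to the $p$-th roots of unity, so it is trivial on $\bar J$. Therefore $J$ is abelian. Since $J$ does not consist of scalars, its eigenspace decomposition $\mu$ lies in $(\D')^Q$.

Let $\lambda\in(\D')^Q$. Then $J$ does not act transitively on the parts of $\lambda$. Otherwise the stabilizer in $Q$ of a part would be a proper open subgroup. It would lie in a normal subgroup of index $p$, and that subgroup also contains $J$, which contradicts transitivity. So adding up the parts in each $J$-orbit gives an element $\lambda/J$ of $(\D')^Q$. Let $\lambda'$ be obtained by splitting each part of $\lambda/J$ into its $J$-eigenspaces. Then
\[ \lambda\ \le\ \lambda/J\ \ge\ \lambda'\ \le\ \mu \]
is a zigzag of $W$-equivariant order-preserving self-maps of $(\D')^Q$. It yields simplicial homotopies in $\OO_W$ that contract $(\D'_\bullet)^Q$. The simplicial object $\D^Q_\bullet$ contracts to $\hat1$. Hence $S(\mathcal{C})$ is acyclic.

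For the other two cases we need a construction. Suppose that $\bar Q$ is elementary abelian and that $Q$ acts transitively on the parts of a decomposition $\lambda$. The stabilizer $Q'$ of a part $A$ is normal in $Q$. For $\psi\in\Hom(Q/Q',S^1)$, let $d_\psi\in H$ act on the part $qA$ by the scalar $\psi(q)$. Then
\begin{equation}\label{eq:d}
d_\psi^p=1\qquad\text{and}\qquad d_\psi\,q\,d_\psi^{-1}=\psi(q)\,q\quad\text{for all }q\in Q.
\end{equation}
The element $d_\psi$ fixes every decomposition that is refined by $\lambda$, and the parts of $\lambda$ are the joint eigenspaces of the $d_\psi$.

\emph{Case 2: $\bar Q$ is elementary abelian and $\C^n$ is a reducible $Q$-representation.} We show that $S(\mathcal{C})=0$. Let $\sigma$ be a chain with finite stabilizer $W_\sigma$, and let $\lambda=\lambda_0$. Consider the unitary maps that commute with $Q$ and preserve each part of $\lambda$. They form a product of unitary groups, with at least one factor for each $Q$-orbit of parts, and they fix $\sigma$. Since $W_\sigma$ is finite and $Q$ has identity component $S^1$, this product is $S^1$. In particular $Q$ acts transitively on the parts, so the $d_\psi$ are defined.

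If all $d_\psi$ were in $Q$, then every unitary map commuting with $Q$ would preserve the parts and so would be a scalar. This contradicts reducibility. Hence some $d_\psi$ gives an element of order $p$ in $W_\sigma$.

Let $N_1\subset N_H(Q)$ be the normal subgroup that acts trivially on $\bar Q$. The centralizer of $Q$ is connected, and the quotient of $N_1$ by it embeds into the $p$-group $\Hom(\bar Q,S^1)$. So the image of $N_1$ in $\pi_0W$ is a normal $p$-subgroup, and it acts trivially on the simple module $V$. By \eqref{eq:d} we have $d_\psi\in N_1$. Thus $W_\sigma$ has a subgroup of order $p$ that acts trivially on $V$, and $N_{W_\sigma}V=0$.

\emph{Case 3: $\bar Q$ is elementary abelian and $\C^n$ is irreducible.} By Schur's lemma the commutator pairing on $\bar Q$ is non-degenerate. So $\bar Q$ is a symplectic space $\F_p^{2k}$, and the Stone--von Neumann theorem gives $n=p^k$. A central extension of $\bar Q$ by $S^1$ is determined by its commutator pairing. Hence every symplectic automorphism of $\bar Q$ lifts to an automorphism of $Q$ that fixes $S^1$. By the same theorem, this lift is a conjugation in $H$. An element of $N_1$ acts on $Q$ by an inner automorphism, because the pairing is non-degenerate, and so it lies in $Q$. Thus $W=\mathrm{Sp}_{2k}(\F_p)$.

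By irreducibility, $Q$ is transitive on the parts of any $\lambda\in\D^Q$, and the $d_\psi$ lie in $N_1=Q$. Their images form an isotropic subspace of $\bar Q$. By \eqref{eq:d}, it consists precisely of the elements that act by a scalar on each part. Conversely, an isotropic subspace $I$ has an abelian normal preimage in $Q$, whose $|I|$ eigenspaces form an element of $\D^Q$. These constructions identify $\D^Q$ with the poset of isotropic subspaces, ordered by reverse inclusion, as in \cite{AL20}. A chain $\sigma$ of degree $j$ is therefore a flag of $j$ non-zero isotropic subspaces. There are none for $j>k$.

For $j<k$, the group $B=W_\sigma$ is a parabolic subgroup of $W$ that is not a Borel subgroup. It contains a Sylow $p$-subgroup $B_p$ of $W$. By the Bruhat decomposition, $B_p$ has no free orbit on $W/B$, so $N_{B_p}$ annihilates $\F_p[W/B]$. Suppose that $N_BV\ne0$. Then $V$ has a non-zero $B$-fixed vector and is a quotient of $\F_p[W/B]$. So $N_{B_p}V=0$, and hence $N_BV=0$, a contradiction. Thus $S(\mathcal{C})$ is concentrated in degree $k$.
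\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pure}]
A contravariant simple functor has finite values, so its $\F_p$-linear dual is a covariant simple functor. Proposition \ref{prop:vanish} therefore holds for both variances.

We work in the idempotent completion of $\A$, to which all additive functors extend. Let $f\colon Y\to Y'$ be a morphism such that $S(f)$ is injective for every covariant simple $S$. Then $f$ is split injective. Otherwise the cokernel of $\A(Y',-)\to\A(Y,-)$ would be a non-zero functor generated by $\id_Y$. By Zorn's lemma it would have a simple quotient $S$, and the class of $\id_Y$ would be a non-zero element of the kernel of $S(f)$. Dually, $f$ is split surjective if $S(f)$ is injective for every contravariant simple $S$.

Consequently, if the lowest non-zero term of $\mathcal{C}$ is in a degree $j$ with $p^j\ne n$, then the differential leaving it is split injective, and we can remove a contractible direct summand. The same applies to the highest non-zero term. Repeating this, we write $\mathcal{C}$ as the sum of a contractible complex and a complex concentrated in the degrees $j$ with $p^j=n$. The homotopy category of $G$-spectra is idempotent complete, so we can apply $\Lambda$ to this decomposition.
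\end{proof}

\section{Bar resolutions}\label{sec:bar}
\subsection{Definition}
Let $\LL(r)$ be the $G$-space of linear isometric embeddings $\U^r\to\U$. These spaces form an $E_\infty$ $G$-operad. Let $C$ be the associated monad on based $G$-spaces. If $Y$ is filtered, we filter $CY$ by the sum of the weights of the labels. Then $C$ is a monad on filtered $G$-spaces, and
\begin{equation}\label{eq:grC}
\gr_nCY=\bigvee_{r\ge1}D_r(\gr Y)_n.
\end{equation}
Here $D_r(Y')=\LL(r)_+\wedge_{\Sigma_r}(Y')^{\wedge r}$, $\gr Y=\bigvee_m\gr_mY$, and the subscript $n$ denotes the wedge summand of total weight $n$.

Let $K$ be either $K_u$ or $K_s$. The space $K(Z)$ is a filtered $C$-algebra, by moving the labels along isometries in the first case and by addition in the second. The map $K_u\to K_s$ respects these structures. We put $M=K(S^1)$. It is $G$-connected, and so are the spaces $C^jM$.

For a based $G$-space $Z$, the functor $Y\mapsto C(Y\wedge Z)$ is a right $C$-module by means of the composite $C(CY\wedge Z)\to CC(Y\wedge Z)\to C(Y\wedge Z)$. The two-sided bar construction is thus an augmented simplicial filtered $G$-space
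\begin{equation}\label{eq:bar}
C(C^\bullet M\wedge Z)\to K(S^1\wedge Z).
\end{equation}

\begin{Def}[Filtered resolutions]
Taking $Z=S^V$ in \eqref{eq:bar} defines a simplicial filtered orthogonal $G$-spectrum $P_\bullet$, with
\[ F_nP_j(V)=F_nC(C^jM\wedge S^V). \]
We write $P^u_\bullet$ for $K=K_u$ and $P^s_\bullet$ for $K=K_s$.
\end{Def}

The spectrum $V\mapsto F_nK(S^1\wedge S^V)$ is a model for $\Sigma ku^n$ or $\Sigma Sp^n$. So $F_nP^u_\bullet$ is augmented over $\Sigma ku^n$, and $F_nP^s_\bullet$ over $\Sigma Sp^n$.

\subsection{Realization and exactness}
\begin{Lemma}\label{lem:special}
Let $T$ be a finite $G$-set and $Y$ a filtered $G$-space. The natural maps
\[ C(Y\wedge T_+)\to\map(T,CY)\qquad\text{and}\qquad K(S^1\wedge T_+)\to\map(T,M) \]
are filtered $G$-homotopy equivalences, where the targets are filtered by total weight.
\end{Lemma}
\begin{proof}
For $K_s$ the map is a homeomorphism. The other two maps are treated together. Choose a $G$-isometry $a\colon\U\oplus(\C[T]\otimes\U)\to\U$. A map in the opposite direction is obtained by moving the labels with index $x\in T$ along the isometry $u\mapsto a(0,x\otimes u)$.

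Both composites are given by this same rule. Deform it through the isometries
\[ u\mapsto a(\cos\alpha\cdot u,\ \sin\alpha\cdot x\otimes u) \]
to $u\mapsto a(u,0)$, and then to the identity along a path in $\LL(1)^G$. These deformations are equivariant and preserve weights. They also keep orthogonal labels orthogonal, including labels with different indices.
\end{proof}

\begin{Prop}\label{prop:real}
The augmentations $|F_nP^u_\bullet|\to\Sigma ku^n$ and $|F_nP^s_\bullet|\to\Sigma Sp^n$ are equivalences.
\end{Prop}
\begin{proof}
For $Z=T_+$, Lemma \ref{lem:special} identifies \eqref{eq:bar} with $\map(T,C^{\bullet+1}M)\to\map(T,M)$. The unit of $C$ provides an extra degeneracy that is equivariant and preserves weights. So \eqref{eq:bar} becomes a $G$-equivalence after realization, in each filtration.

A representation sphere is the realization of a degreewise finite simplicial $G$-set. The functors of $Z$ in \eqref{eq:bar} commute with this realization, and the resulting simplicial $G$-spaces are proper. Interchanging the two realizations shows that the augmentation is a $G$-equivalence at every representation $V$.
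\end{proof}

\begin{Prop}\label{prop:exact}
Let $P_\bullet$ be the $p$-localization of $P^u_\bullet$ or $P^s_\bullet$. For every based $G$-space $Z$, the chain complex $[\Sigma^\infty Z,P_\bullet]^G$ is a resolution of $[\Sigma^\infty Z,|P_\bullet|]^G$.
\end{Prop}
\begin{proof}
Consider the $\Gamma$-$G$-spaces $C(C^jM\wedge-)$ and $K(S^1\wedge-)$. They are special by Lemma \ref{lem:special}, and their values at $S^0$ are $G$-connected. By the theorem of Segal and Shimakawa, their values on spheres form $G\Omega$-spectra; see \cite{Shi89} and \cite[App.~B]{Sch18}. (For the first of them this is also the equivariant approximation theorem, see \cite{GM17}.)

So, before localization, $\Omega^\infty$ takes the augmented simplicial spectrum to $C^{\bullet+1}M\to M$, which has an extra degeneracy. All fixed point spaces here are connected infinite loop spaces, so the extra degeneracy persists after $p$-localization. Hence the augmented simplicial abelian group in the statement has an extra degeneracy as a simplicial set. Its homotopy groups are the homology groups of its chain complex, and the claim follows.
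\end{proof}

\subsection{Splitting the filtration}
\begin{Lemma}\label{lem:linear}
For $r\geq2$ and any well-based $G$-space $Y'$, the spectrum $V\mapsto D_r(Y'\wedge S^V)$ is trivial. Consequently the unit of $C$ induces equivalences $\Sigma^\infty F_nC^jM\to F_nP_j$.
\end{Lemma}
\begin{proof}
Let $G'\le G$. The $G'$-fixed points of $D_r(Y'\wedge S^V)$ are a wedge indexed by conjugacy classes of actions of $G'$ on $r$ letters. Each summand is a homotopy orbit space of a suspension by $(V\otimes\R^r)^{G'}$. Since $r\ge2$, the difference $\dim(V\otimes\R^r)^{G'}-\dim V^{G'}$ tends to infinity as $V$ exhausts the universe. So all geometric fixed points of the spectrum vanish. The second claim follows from \eqref{eq:grC} by induction on $n$, because $\LL(1)$ is $G$-contractible.
\end{proof}

\begin{Prop}\label{prop:split}
Each map $F_{n-1}P^u_j\to F_nP^u_j$ has a retraction in the homotopy category.
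\end{Prop}
\begin{proof}
Call a filtered $G$-space $Y$ \emph{split} if each map $\Sigma^\infty F_nY\to\Sigma^\infty\gr_nY$ has a section. By Lemmas \ref{lem:miller} and \ref{lem:linear}, it suffices to show that $CY$ is split if $Y$ is.

The map $(F_mY)_+\to F_mY$ has a stable section. So the composite $(F_mY)_+\to\gr_mY$ has a stable section $s_m$. By \eqref{eq:grC}, the space $\gr_nCY$ is equivalent to the wedge of the spaces $\bigwedge_mD_{a_m}(\gr_mY)$, over all sequences $(a_m)$ with $\sum ma_m=n$. The equivariant extended powers $D_a$ extend to functors on $G$-spectra \cite[Ch.~VI]{LMS86}. We can therefore form
\[ \bigwedge_m\Sigma^\infty D_{a_m}(\gr_mY)\xrightarrow{\ \bigwedge D_{a_m}(s_m)\ }\Sigma^\infty_+\prod_m\bigl(\LL(a_m)\times_{\Sigma_{a_m}}(F_mY)^{a_m}\bigr)\longrightarrow\Sigma^\infty F_nCY. \]
The second map is operad composition with a $G$-fixed isometry. Its composite with the projection to $\gr_nCY$ factors through the collapse maps $(F_mY)_+\to\gr_mY$. Hence the total composite is the inclusion of the wedge summand indexed by $(a_m)$.
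\end{proof}

\subsection{Subquotients}
\begin{Prop}\label{prop:gr}
There is an equivalence of simplicial $G$-spectra $\gr_nP^u_\bullet\simeq\Psi(\Sigma^\infty X(n)_\bullet)$.
\end{Prop}
\begin{proof}
A point of $\gr_nC(C^jU\wedge S^V)$ other than the basepoint is a tree with $j+1$ layers of isometries. Each leaf is labeled by a non-zero subspace $A\subset\U$ and an element of $\Lie U(A)$. Each input of the outermost isometry is labeled by a point of $V$.

Moving the leaf labels along all the isometries gives pairwise orthogonal subspaces of $\U$. They form a decomposition $\lambda_0$ of their sum, which is an $n$-plane. Grouping the leaves by the inner $j$ layers gives coarser decompositions $\lambda_1\le\dots\le\lambda_j$. The parts of $\lambda_j$ correspond to the inputs of the outermost isometry. Sending the points with $\lambda_j\ne\hat1$ to the basepoint, we obtain a map
\[ \gr_nP^u_j(V)\to\bigl(\mathbf{L}_+\wedge_{U(n)}X(n)_j\bigr)\wedge S^V. \]

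These maps are compatible with the spectrum structure and with the simplicial structure. The degeneracies repeat a decomposition and the faces omit one. The face given by the action on $U$ omits $\lambda_0$ and forms block sums of Lie algebra elements, which is the map prescribed by $\theta$.

The summands that we collapsed are trivial spectra by Lemma \ref{lem:linear}. The remaining summands are indexed, on both sides, by the $U(n)$-orbits of chains $\sigma$ with $\lambda_j=\hat1$. Let $J$ be the stabilizer of $\sigma$. On the corresponding summand, the map has the form
\[ (\mathbf{L}'_+\wedge_JS^{\Lie J})\wedge S^V\to(\mathbf{L}_+\wedge_JS^{\Lie J})\wedge S^V, \]
where $\mathbf{L}'$ is the product of the spaces of isometries attached to the vertices and leaves of the tree. Since $\U$ is complete, both $\mathbf{L}'$ and $\mathbf{L}$ are universal $(G\times J)$-spaces for the graphs of homomorphisms from subgroups of $G$ to $J$. So the map is a $G$-equivalence.
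\end{proof}

\subsection{Comparison to symmetric products}
\begin{Prop}\label{prop:retract}
In the homotopy category of filtered $G$-spectra, the maps $P^u_j\to P^s_j$ have sections $\rho_j$ such that the maps $\gr_n\rho_j$ commute with all faces and degeneracies.
\end{Prop}
\begin{proof}
Filter $S^1$ by $F_1S^1=S^1$. A $G$-fixed line in $\U$ gives a filtered map $\iota\colon S^1=U(1)\to U$. Its composite $\iota'$ with $U\to K_s(S^1)$ is the standard inclusion. This is a filtered equivalence, since $\gr_rK_s(S^1)=S^r/\Sigma_r$ is contractible for $r\ge2$. Let $\rho_j$ be induced by $C^j\iota$ and the inverse of $C^j\iota'$. It is a section. By naturality it commutes with all simplicial operators except the face given by the action on $M$.

By \eqref{eq:grC}, the spectrum $V\mapsto\gr_nC(C^{j-1}Y\wedge S^V)$ is a homotopy functor of the graded $G$-space $\gr Y$. So for the remaining face it suffices to show that the two maps
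\[ \gr CS^1\xrightarrow{C\iota}\gr CU\to\gr U\qquad\text{and}\qquad\gr CS^1\to\gr K_s(S^1)\simeq\gr S^1\xrightarrow{\ \iota\ }\gr U \]
are $G$-homotopic in each weight $r$.

For $r=1$ this holds because $\LL(1)$ is $G$-contractible. For $r\ge2$ the second map is null. The first is the map $D_rS^1\to\gr_rU$ induced by the $\Sigma_r$-equivariant inclusion $S^r\to S^{\Lie U(r)}$ of the diagonal matrices. The permutation matrices fix a non-zero vector orthogonal to the diagonal, namely the matrix with entries $0$ on the diagonal and $\sqrt{-1}$ elsewhere. Translating to infinity along this vector gives an equivariant null-homotopy.
\end{proof}

\section{Exactness}\label{sec:exact}
\subsection{Filtered simplicial spectra}
For a simplicial spectrum $Y$ we write $N(Y)$ for its normalized chain complex in the homotopy category. We write $\sk_jY$ for the skeleta of $|Y|$, and $c_jY=|Y|/\sk_jY$. Thus $c_{-1}Y=|Y|$ and $\sk_jY/\sk_{j-1}Y\simeq\Sigma^jN_j(Y)$.

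\begin{Lemma}\label{lem:skeleta}
\begin{enumerate}[(i)]
\item If $N(Y)$ is contractible in degrees $\le k$, then $\sk_kY\to|Y|$ is null.
\item If $N(Y)$ is bounded and contractible in degrees $\ge k$, then $|Y|\to c_{k-1}Y$ is null.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) For $0\le j\le k$, the kernel of $d$ on $N_j$ is a direct summand, and $N_{j+1}$ maps onto it by a split surjection. Assume that $\sk_jY\to\Sigma^jN_j$ is the inclusion of $\Sigma^j\ker d$, which is true for $j=0$. Then the attaching map $\Sigma^jN_{j+1}\to\sk_jY$ is split surjective. So $\sk_jY\to\sk_{j+1}Y$ is null, and the assumption holds for $j+1$.

(ii) This is the dual argument, by descending induction on $j\geq k$. Assume that $\Sigma^jN_j\to c_{j-1}Y$ is the split projection onto the $j$-fold suspension of the cokernel of $d\colon N_{j+1}\to N_j$, which is true for large $j$. Then the connecting map $c_{j-1}Y\to\Sigma^jN_{j-1}$ is split injective. So $c_{j-2}Y\to c_{j-1}Y$ is null, and the assumption holds for $j-1$.
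\end{proof}

\begin{Prop}\label{prop:formal}
Let $0=F_0P\to F_1P\to\dots$ be a sequence of simplicial $G$-spectra with colimit $P$. Suppose that
\begin{enumerate}[(a)]
\item each map $F_{n-1}P_j\to F_nP_j$ has a retraction in the homotopy category,
\item each complex $N(\gr_nP)$ is pure of weight $n$, and
\item $[\Sigma^\infty Z,P_\bullet]^G$ is a resolution of $[\Sigma^\infty Z,|P|]^G$ for every based $G$-space $Z$.
\end{enumerate}
Then $|\gr_nP|$ is trivial unless $n$ is a power of $p$, and $|\gr_{p^k}P|$ is a retract of $\Sigma^k\gr_{p^k}P_k$. Moreover, every map $\Sigma^k\Sigma^\infty Z\to|P/F_{p^k-1}P|$ becomes null in $|P/F_{p^k}P|$.
\end{Prop}
\begin{proof}
Let $Y=\gr_nP$. If $n$ is not a power of $p$, then $|Y|$ is trivial by Lemma \ref{lem:skeleta}(ii) with $k=0$. If $n=p^k$, the same lemma shows that $\sk_kY\to|Y|$ has a section and factors through $\Sigma^kN_k(Y)$. This proves the first two claims.

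Next consider a degreewise split extension of complexes, and suppose that the subcomplex and the quotient have contractions $s'$ and $s''$ in the same set of degrees. If the differential is the first matrix below, then the second is a contraction in those degrees which extends $s'$:
\[ \begin{pmatrix}d'&\delta\\0&d''\end{pmatrix},\qquad\begin{pmatrix}s'&-s'\delta s''\\0&s''\end{pmatrix}. \]
Put $F=F_{p^k-1}P$. By (a), (b) and induction on the weight, $N(F)$ is bounded and contractible in degrees $\ge k$. In the same way $N(P/F_{p^k}P)$ is contractible in degrees $\le k$. Here the contractions on the finite stages extend one another, and by (a) each term is the sum of its graded pieces, so they define a contraction of the whole complex. Lemma \ref{lem:skeleta} now shows that
\begin{equation}\label{eq:null}
|F|\to c_{k-1}F\qquad\text{and}\qquad\sk_k(P/F_{p^k}P)\to|P/F_{p^k}P|\qquad\text{are null.}
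\end{equation}

Put $Y_j=\Sigma^{-j}c_{j-1}P$, so that there are fiber sequences $Y_{j+1}\to N_j(P)\to Y_j$. We claim that $N_j(P)\to Y_j$ is surjective on $[\Sigma^\infty Z,-]^G$ for all $Z$. For $j=0$ this is part of (c). Assume it holds for $j$. Applying it to the suspension of $Z$, we see that $[\Sigma^\infty Z,Y_{j+1}]^G$ injects into $[\Sigma^\infty Z,N_j(P)]^G$. Its image consists of cycles (for $j=0$, of elements in the kernel of the augmentation). These are boundaries by (c), so the claim holds for $j+1$. It follows that every map $\Sigma^k\Sigma^\infty Z\to c_{k-1}P$ becomes null in $c_kP$.

Now let $f\colon\Sigma^k\Sigma^\infty Z\to|P/F|$ be given. The composite
\[ |P/F|\to c_{k-1}(P/F)\to\Sigma c_{k-1}F \]
factors through $\Sigma|F|\to\Sigma c_{k-1}F$, so it is null by \eqref{eq:null}. Hence the image of $f$ in $c_{k-1}(P/F)$ lifts to $c_{k-1}P$. By the previous paragraph it becomes null in $c_k(P/F)$. So $f$ lifts to $\sk_k(P/F)$, and by \eqref{eq:null} it becomes null in $|P/F_{p^k}P|$.
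\end{proof}

\subsection{The main theorem}
Let $R^\bullet$ be the $p$-localization of $Sp^\bullet$, $ku^\bullet$ or $\Sigma^{-1}A_\bullet/A_0$, with colimit $R$. In each case $R^0=0$. We put
\[ L_k=\Sigma^{-k}\bigl(R^{p^k}/R^{p^k-1}\bigr),\qquad E_k=\Sigma^{-k}\bigl(R/R^{p^k-1}\bigr). \]

\begin{Theorem}\label{thm:main}
Let $G$ be a finite $p$-group.
\begin{enumerate}[(i)]
\item The map $R^{n-1}\to R^n$ is an equivalence of $G$-spectra unless $n$ is a power of $p$. In particular there are fiber sequences $E_{k+1}\to L_k\to E_k$.
\item Each $\Sigma L_k$ is a retract of the $p$-local suspension spectrum of a $G$-connected space.
\item Each map $\Omega^\infty\Sigma L_k\to\Omega^\infty\Sigma E_k$ has a section up to $G$-homotopy.
\end{enumerate}
\end{Theorem}
\begin{proof}
Localize at $p$, and let $P'$ be the fiber of $P^u\to P^s$. By Proposition \ref{prop:real}, the realizations of $F_nP^s$, $F_nP^u$ and $F_nP'$ are $\Sigma Sp^n$, $\Sigma ku^n$ and $Sp^n/ku^n\simeq A_n/A_0$. So in each of the three cases we have a filtered simplicial spectrum $P$ with $|F_nP|\simeq\Sigma R^n$. We check the hypotheses of Proposition \ref{prop:formal}.

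For $P^u$, condition (a) is Proposition \ref{prop:split}, and (b) follows from Proposition \ref{prop:gr} and Theorem \ref{thm:pure}. By Proposition \ref{prop:retract}, the filtered spectra $P^s_j$ and $P'_j$ are retracts of $P^u_j$, and the complexes $N(\gr_nP^s)$ and $N(\gr_nP')$ are retracts of $N(\gr_nP^u)$. So (a) and (b) hold in all three cases.

Condition (c) for $P^u$ and $P^s$ is Proposition \ref{prop:exact}. The maps $P^u_j\to P^s_j$ have sections. So does $\Omega^\infty|P^u|\to\Omega^\infty|P^s|$, which is the localization of $U\to K_s(S^1)$. Applying $[\Sigma^\infty Z,-]^G$ to $P'\to P^u\to P^s$ therefore gives a short exact sequence of augmented complexes. This proves (c) for $P'$.

Parts (i) and (ii) now follow from Proposition \ref{prop:formal}, since $\gr_nP_k$ is a retract of $\Sigma^\infty(\gr_nC^kU)_{(p)}$. For (iii), apply the last statement of that proposition to $Z=\Omega^\infty\Sigma E_k$ and the counit $\Sigma^\infty Z\to\Sigma E_k$. The counit becomes null in $\Sigma^2E_{k+1}$, so it lifts to $\Sigma L_k$. The adjoint of a lift is a section.
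\end{proof}

\begin{Cor}\label{cor:main}
For every finite $p$-group $G$, the sequence
\[ \dots\to\pi_*^G(L_2)\to\pi_*^G(L_1)\to\pi_*^G(L_0)\to\pi_*^G(R)\to0 \]
is exact. For $n\geq1$, the maps $\pi_*^G(R^n)\to\pi_*^G(R)$ and $\pi_*^G(R^n)\to\pi_*^G(R^{pn})$ have the same kernel. In particular,
\[ \pi_i^G(Sp^n)_{(p)}\to\pi_i^G(Sp^{pn})_{(p)} \]
is zero for all $i>0$.
\end{Cor}
\begin{proof}
By parts (i) and (ii) of the theorem, the spectra $L_k$ and $E_k$ are connective. So (iii) gives short exact sequences
\[ 0\to\pi_*^G(E_{k+1})\to\pi_*^G(L_k)\to\pi_*^G(E_k)\to0, \]
which splice to the stated sequence. If $p^{k-1}\le n<p^k$, then $R/R^n\to R/R^{pn}$ is a suspension of $E_k\to\Sigma E_{k+1}$, so it is zero on homotopy groups. A class in $\pi_i^G(R^n)$ that vanishes in $R$ comes from $\pi_{i+1}^G(R/R^n)$, and hence it vanishes in $R^{pn}$. The last claim follows because $\pi_i^G(H\Z)=0$ for $i>0$.
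\end{proof}

\section{Examples}\label{sec:exa}
\subsection{The trivial group}
For $G=\{e\}$, Theorem \ref{thm:main} gives the two exact complexes of $p$-local spectra
\[ \dots\to\Sigma^{-2}ku^{p^2}/ku^p\to\Sigma^{-1}ku^p/ku^1\to\Sigma^\infty\C P^\infty_+\to ku \]
and
\[ \dots\to\Sigma^{-3}A_{p^2}/A_p\to\Sigma^{-2}A_p/A_1\to\Sigma^{-1}A_1/A_0\to ku\to H\Z \]
conjectured by Arone and Lesh. For the second, we splice the resolution of the fiber of $ku\to H\Z$ with this map, which has a section after applying $\Omega^\infty$.

\subsection{Low degrees}
The spectrum $R/R^{p^k}\simeq\Sigma^{k+1}E_{k+1}$ is $(k+1)$-connective. So $\pi_i^G(R^{p^k})\to\pi_i^G(R)$ is an isomorphism for $i<k$, with a range that does not depend on the $p$-group $G$. For example, $\pi_0^G(ku^p)_{(p)}$ is the $p$-localized representation ring of $G$. Thus the relations in Brauer induction for a $p$-group already appear in rank $p$, and the groups $\pi_0^G(L_k)$ continue this presentation to a resolution.

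\subsection{Subgroup lattices}
By \cite{Hau18}, the groups $\pi_*^G(Sp^n)\otimes\mathbb{Q}$ are the $G$-coinvariants of the rational homology of the complex of chains of subgroups $G_0<\dots<G_j$ with $[G_j:G_0]\le n$. The rational form of the last statement of Corollary \ref{cor:main} can be seen directly in this description. Multiply the subgroups successively by the terms of a chief series of the $p$-group $G$. This contracts the complex for $n$ inside the complex for $pn$, because each step of the homotopy raises the total index by a factor of at most $p$.

\subsection{Other finite groups}\label{sec:nonp}
Let $G$ be cyclic of prime order $q>p$. By \cite{Sch17}, the group $\pi_0^G(Sp^n)$ is the Burnside ring of $G$ for $1\le n<q$. The class $q-[G/e]$ in $\pi_0^G(Sp^1)_{(p)}$ therefore vanishes in $H\Z$ but not in $Sp^p$. So the main theorem does not extend to all finite groups.

\end{document}
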